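\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\La}{\Lambda}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ca}{{\mathcal C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On complete systems and analytic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a normal operator becomes triangular after a trace class perturbation exactly when its spectral measure is carried by countably many compact sets of zero analytic capacity. The same method shows that every incomplete system of reproducing kernels in the Fock space extends to a complete and minimal one. This answers a question of Belov.
\end{abstract}

\section{The Weyl--von Neumann and Belov Theorems}

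\subsection{The Weyl--von Neumann Theorem}
All Hilbert spaces below are complex and separable, and all operators on them are bounded. A system of vectors is complete if its linear span is dense. It is minimal if none of its members lies in the closed span of the others.

An operator $T$ is called diagonal (triangular) if its matrix in some orthonormal basis $e_1,e_2,\dots$ is diagonal (upper triangular). Thus $T$ is triangular exactly when its root vectors, that is, the solutions of the equations $(T-\lambda)^nx=0$, form a complete system. By the spectral measure of a normal operator we mean a finite positive measure with the same null sets as its resolution of the identity.

By the Weyl--von Neumann theorem, every self-adjoint operator is diagonal up to a Hilbert--Schmidt perturbation. For normal operators, Berg \cite{berg} obtained a compact perturbation and Voiculescu \cite{v79} a Hilbert--Schmidt one. In the trace class there is an obstruction, which comes from the Kato--Rosenblum theorem:

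\begin{theorem}[see \cite{vs}, Section 3]
A self-adjoint operator is diagonal up to a trace class perturbation if and only if its spectral measure is singular.
\end{theorem}

We ask which normal operators acquire a complete system of eigenvectors, or of root vectors, after a trace class perturbation.

A compact set $K\subset\C$ is called removable, or of zero analytic capacity $\gamma$, if all bounded analytic functions on $\C\setminus K$ are constant.

\begin{definition}
A measure on $\C$ is $\gamma$-singular if it is carried by a countable union of removable compact sets.
\end{definition}

For measures on the real line this is the usual singularity. Our first result is

\begin{theorem}
For a normal operator $N$ the following are equivalent:

(i) $N+F$ is triangular for some trace class operator $F$.

(ii) There are operators $F$ of arbitrarily small trace norm such that the eigenvectors of $N+F$ form a complete system.

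(iii) The spectral measure of $N$ is $\gamma$-singular.

\noindent If they hold and $N$ has spectral multiplicity at most $m$, then the operators $F$ in (ii) can be taken of rank at most $m$.
\end{theorem}

We know of no earlier description of these operators. Triangularity modulo compact operators goes back to Halmos \cite{h}, and its versions for the Schatten classes to Voiculescu \cite{v73}. For diagonalization modulo normed ideals, see the survey \cite{vs}.

Makarov \cite{mak} studied how trace class perturbations change the spectrum of a normal operator. Completeness of rank one perturbations of compact self-adjoint and normal operators is treated in \cite{by} and \cite{bar}.

The closest work is the recent paper of Guo, Jiang, Wang and Zhu \cite{gjwz}. They use analytic capacity to produce invariant subspaces for trace class perturbations of normal operators, and hyperinvariant ones when the spectrum of the normal operator is not removable. Our proof of (i)$\Rightarrow$(iii) shares two ingredients with their work: principal values of Cauchy integrals, and a choice of coefficients which cancels the perturbation. See also the diagonalization maps of Putinar and Yakubovich \cite{py}. The main new step is (iii)$\Rightarrow$(ii).

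\subsection{Belov's Theorem}
Let $\Omega\subset\C$ be a domain. When we speak of a Hilbert space $X$ of analytic functions on $\Omega$, we require the point evaluations to be continuous, so that $h(\lambda)=\langle h,k_\lambda\rangle$. The vectors $k_\lambda$ are the reproducing kernels of $X$.

\begin{theorem}[\cite{bel}]
In a de Branges space of entire functions, each incomplete system of reproducing kernels is contained in a complete and minimal one. In particular, this holds for exponential systems in $L^2(-\pi,\pi)$.
\end{theorem}

The proof relies on the orthogonal bases of reproducing kernels supplied by de Branges' theory. Belov asked (\cite{bel}, Section 4) whether the theorem remains true in the Fock space, which consists of the entire functions that are square integrable over $\C$ with the weight $e^{-\pi|z|^2}$. This space has no such bases.

\begin{definition}
A space $X\ne\{0\}$ of analytic functions on $\Omega$ has the division property if $h(z)/(z-w)\in X$ whenever $h\in X$, $w\in\Omega$ and $h(w)=0$.
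\end{definition}

The functions of such a space have no common zero. We call $\Omega$ a Liouville domain if all bounded analytic functions on $\Omega$ are constant. The plane is an example, and so is the complement of any removable compact set.

\begin{theorem}
Let $X$ be a Hilbert space of analytic functions on a Liouville domain, with the division property. Then each incomplete system of reproducing kernels in $X$ is contained in a complete and minimal one.

On every other domain there is a Hilbert space with the division property which has no complete and minimal system of reproducing kernels.
\end{theorem}

No growth or symmetry condition is imposed on $X$. In particular, the answer to Belov's question is positive. The Bargmann transform takes the time-frequency shifts of the Gaussian to multiples of the reproducing kernels of the Fock space, and we get

\begin{corollary}
Each incomplete system $\{e^{2\pi iyt}e^{-\pi(t-x)^2}:(x,y)\in\La\}$ in $L^2(\R)$ is contained in a complete and minimal system of the same form.
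\end{corollary}

\section{Generic Functions and Rank One Perturbations}

Theorems 2 and 4 rest on one fact: on a Liouville domain, a generic function is determined by its zeros. Here a property holds for generic $u\in X$ if it holds on a dense $G_\delta$ subset of $X$.

\begin{theorem}
Let $X$ be a Hilbert space of analytic functions on a Liouville domain $\Omega$. Let $f_0$ be analytic on $\Omega$, and assume that the functions of $f_0+X$ have no common zero. Then for generic $u\in X$ the function $f=f_0+u$ has only simple zeros, and every $h\in X$ vanishing at all of them is a constant multiple of $f$.
\end{theorem}

Recall that a vector $b$ is cyclic for an operator $T$ if the system $b,Tb,T^2b,\dots$ is complete. The next result does not require normality.

\begin{theorem}
Let $T$ be an operator on $H$ whose spectrum lies in a removable compact set $K$, and let $b$ be cyclic for $T$. Then for generic $a\in H$ all roots of the equation
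\begin{equation}\label{char}
\langle(\lambda-T)^{-1}b,a\rangle=1,\qquad \lambda\in\C\setminus K,
\end{equation}
are simple, and the corresponding vectors $(\lambda-T)^{-1}b$ form a complete system of eigenvectors of $T+\langle\cdot,a\rangle b$.
\end{theorem}

This covers all cyclic compact operators and all cyclic quasinilpotent operators. The assumption on $K$ cannot be relaxed:

\begin{corollary}
A compact set $K$ is removable if and only if every cyclic operator with spectrum in $K$ has a rank one perturbation with a complete system of eigenvectors.
\end{corollary}

\medskip\noindent{\bf Remark 1}. In Theorem 2 one cannot replace ``triangular'' by ``diagonal''. Let $\mu$ be the distribution of $3\sum_{k\geq1}(\eps_k+i\eps_k')4^{-k}$, where the digits $\eps_k,\eps'_k\in\{0,1\}$ are independent and uniformly distributed. Its support is the four corner Cantor set, which is removable by a theorem of Garnett and Ivanov, see \cite{tb}. Hence the operator $N$ of multiplication by $z$ on $L^2(\mu)$ has triangular perturbations of rank one. On the other hand, $\Re z+2\Im z$ is uniformly distributed on $[0,3]$. Theorem 1, applied to $\Re N+2\Im N$, shows that no trace class perturbation of $N$ is diagonal.

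\medskip\noindent{\bf Remark 2}. Suppose the spectral measure of $N$ is the length measure on a compact set $E$ of finite length. By the theorems of Calder\'on and David (see \cite{tb}), a compact set of finite length is removable exactly when it meets every rectifiable curve in zero length. So $N$ is triangular modulo the trace class if and only if $E$ is purely unrectifiable.

\section{Auxiliary Results}

\noindent{\bf 1}. We begin with facts about analytic capacity, for which we refer to \cite{tb}. A removable compact set is nowhere dense and has connected complement. Compact subsets and finite unions of removable compact sets are removable.

The next proposition is due to Tolsa. It is needed only for (i)$\Rightarrow$(iii) in Theorem 2 and for Corollary 2.

\begin{proposition}[\cite{t03}, \cite{t98}; see also \cite{tb}, Chapters 6 and 8]
(i) A compact set is non-removable if and only if it carries a non-zero positive measure $\nu$ such that $\nu(D)\leq r$ for every disc $D$ of radius $r$ and the Cauchy transform is bounded on $L^2(\nu)$.

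(ii) For every such $\nu$ and every finite complex measure $\sigma$, the principal value
$$
\lim_{\eps\to0}\int_{|\zeta-z|>\eps}\frac{d\sigma(\zeta)}{\zeta-z}
$$
exists and is finite for $\nu$-almost every $z$.
\end{proposition}

Given a finite positive measure $\mu$ with compact support and $u\in L^1(\mu)$, we write $\Ca u(z)$ for the principal value above with $\sigma=u\mu$.

\begin{lemma}
Suppose $\mu$ is not $\gamma$-singular. Then there is a non-zero measure $\mu_0$, $0\leq\mu_0\leq\mu$, which has no atoms and has the following properties.

(i) For every $u\in L^1(\mu)$, the value $\Ca u(z)$ exists $\mu_0$-a.e., and
\begin{equation}\label{comm}
\Ca(\zeta u)(z)=z\,\Ca u(z)+\int u\,d\mu\qquad \mu_0\mbox{-a.e.}
\end{equation}

(ii) For every $\eps>0$ there is $\delta>0$ such that for all sequences $u_k\in L^1(\mu)$,
$$
\int\Big(\sum_k|u_k|^2\Big)^{1/2}d\mu\leq\delta\quad\Longrightarrow\quad
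\mu_0\Big\{\sum_k|\Ca u_k|^2>\eps^2\Big\}\leq\eps.
$$
\end{lemma}

By homogeneity, (ii) shows that $\sum|\Ca u_k|^2<\infty$ $\mu_0$-a.e. whenever the integral on the left is finite. We deduce Lemma 1 from Proposition 1 in Section 6.

\medskip\noindent{\bf 2}. Let us call a probability measure on $\Omega$ admissible if it has compact support in $\Omega$ and a bounded density with respect to area. We will use the Liouville property in the following form.

\begin{lemma}
Let $\Omega$ be a Liouville domain, $w\in\Omega$ and $\delta>0$. There is an admissible measure $\nu$ such that
\begin{equation}\label{dual}
|g'(w)|\leq\delta\int|g|\,d\nu\quad\mbox{for all $g$ analytic on $\Omega$}.
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma 2}. Exhaust $\Omega$ by compact sets $Q_n$ which contain $w$ in their interiors. For some $n$ we have $|g'(w)|\leq\delta\max_{Q_n}|g|$ for all $g$. Otherwise there would be functions $g_n$ with $|g_n|\leq1$ on $Q_n$ and $|g_n'(w)|\geq\delta$, and Montel's theorem would give a bounded non-constant limit.

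By the Hahn--Banach theorem, $g'(w)=\int g\,d\sigma$ for a complex measure $\sigma$ on $Q_n$ with $0<\|\sigma\|\leq\delta$. Let $\nu$ be the convolution of $|\sigma|/\|\sigma\|$ with the normalized area measure on a small disc centered at the origin. Since $|g|$ is subharmonic, (\ref{dual}) follows.

\medskip\noindent{\bf 3}. Let $X$ be a Hilbert space of analytic functions on a domain $\Omega$. By the uniform boundedness principle, the unit ball of $X$ is uniformly bounded on compact sets. Hence weakly convergent sequences in $X$ converge locally uniformly.

The main lemma provides a small perturbation $f$ of a given function such that all the quotients $h/f$, $h\in X$, are controlled at once. It is essential that the constants depend neither on $X$ nor on $\nu$.

\begin{lemma}
Let $\varphi\not\equiv0$ be analytic on $\Omega$, let $\nu$ be admissible and let $r>0$. There is $v\in X$ with $\|v\|\leq2r$ such that $f:=\varphi+v\not\equiv0$ and
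\begin{equation}\label{key}
\int\Big|\frac hf\Big|\,d\nu\leq\frac6r\,\|h\|\quad\mbox{for all } h\in X.
\end{equation}
\end{lemma}

We will maximize a geometric mean, as Ortega-Moreno \cite{om} does in his proof of Ball's complex plank theorem \cite{ball}. The maximum is created by a damping factor, and we then divide by the maximizer. For a use of damping and normalization at the maximum on a half-line, see \cite{bu}, Theorem 7.

\medskip\noindent{\bf Proof of Lemma 3}. Set
$$
\Phi(v):=\int\log|\varphi+v|\,d\nu-\frac{\|v\|^2}{r^2},\qquad v\in X.
$$
Since $\nu$ is admissible, $\Phi(0)>-\infty$ and $\Phi(v)\leq\log(C+C\|v\|)-\|v\|^2/r^2$. So a maximizing sequence is bounded, and we may assume that it converges weakly to some $v$. Fatou's lemma and the weak lower semicontinuity of the norm show that $\Phi$ attains its maximum at $v$. Put $f=\varphi+v$. The integral $\int\log|f|\,d\nu$ is finite, and so $f\not\equiv0$.

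We use twice the identity
$$
\frac1{2\pi}\int_0^{2\pi}\log|\alpha+e^{it}\beta|\,dt=\log\max(|\alpha|,|\beta|).
$$
First, average the inequality $\Phi(e^{it}v/2)\leq\Phi(v)$ over $t$. As $\max(|\varphi|,|v|/2)\geq|f|/3$, we get
$$
\int\log|f|\,d\nu-\log3-\frac{\|v\|^2}{4r^2}\leq\int\log|f|\,d\nu-\frac{\|v\|^2}{r^2}.
$$
This gives $\|v\|\leq2r$.

Next, average the inequality $\Phi(v+e^{it}h)\leq\Phi(v)$. The mean value of $\|v+e^{it}h\|^2$ is $\|v\|^2+\|h\|^2$, and therefore
\begin{equation}\label{logp}
\int\log^+\Big|\frac hf\Big|\,d\nu\leq\frac{\|h\|^2}{r^2},\qquad h\in X.
\end{equation}
Let $\|h\|=r$ and $s>0$. Applying (\ref{logp}) to $(e/s)h$, we find that $\nu\{|h/f|>s\}\leq e^2/s^2$. Hence
$$
\int\Big|\frac hf\Big|\,d\nu\leq\int_0^\infty\min\Big(1,\frac{e^2}{s^2}\Big)ds=2e<6.
$$
By homogeneity, this proves (\ref{key}).

\section{Proofs of Theorems 4, 5 and 6}

\subsection{Proof of Theorem 5}
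Write $f_u=f_0+u$. For each $z\in\Omega$, the set $\{u:f_u(z)\ne0\}$ is open and dense in $X$, since $u\mapsto f_u(z)$ is continuous, affine and not identically zero. In particular, $U:=\{u:f_u\not\equiv0\}$ is open and dense.

\medskip\noindent{\bf 1}. For $w\in\Omega$ and $n\geq1$, let $S(w,n)$ be the set of $u\in U$ for which there is an analytic function $g$ on $\Omega$ with
$$
g'(w)=1,\qquad f_ug\in X,\qquad \|f_ug\|\leq n.
$$

This set is closed in $U$. Indeed, let $u_k\in S(w,n)$ tend to $u\in U$, and let $g_k$ be the corresponding functions. We may assume that $f_{u_k}g_k$ converge weakly to some $h$, $\|h\|\leq n$. Every point of $\Omega$ is the center of a closed disc in $\Omega$ on whose boundary $f_u$ has no zeros. The functions $g_k$ converge uniformly on this boundary, hence in the disc. Their limit $g$ is analytic on $\Omega$ and satisfies $g'(w)=1$ and $f_ug=h$.

The set $U\setminus S(w,n)$ is dense. To see this, fix $u_0\in U$ and $r>0$. Take $\nu$ from Lemma 2 with $\delta=r/(12n)$, and apply Lemma 3 to $\varphi=f_{u_0}$. We obtain $u\in U$ with $\|u-u_0\|\leq2r$ such that $f_u$ satisfies (\ref{key}). If $u$ belonged to $S(w,n)$, we would have
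$$
1=|g'(w)|\leq\delta\int\Big|\frac{f_ug}{f_u}\Big|\,d\nu\leq\frac{6n\delta}{r}=\frac12.
$$

By Baire's theorem, generic $u$ lies in $U$ and outside all the sets $S(w,n)$, where $w$ runs over a countable dense subset of $\Omega$. For such $u$, every analytic $g$ with $f_ug\in X$ has $g'=0$ on this dense subset, and so is constant.

\medskip\noindent{\bf 2}. Let $Q\subset\Omega$ be compact. The set of $u$ such that $|f_u|+|f_u'|>0$ on $Q$ is open. We check that it is dense. Given $u\in U$, choose $v\in U$ such that $f_v$ does not vanish at the finitely many zeros of $f_u$ in $Q$. For $t\neq-1$, the function $(f_u+tf_v)/(1+t)$ belongs to $f_0+X$. If it has a multiple zero $z\in Q$, then $f_v(z)\ne0$ and $-t$ is a critical value of $f_u/f_v$. There are at most countably many critical values, so they can be avoided with arbitrarily small $t$.

Exhausting $\Omega$ by compact sets, we see that for generic $u$ all zeros of $f_u$ are simple. If $h\in X$ vanishes at these zeros, then $h/f_u$ is analytic, and by Step 1 it is constant.

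\subsection{Proof of Theorem 4}
(i) Let $\Omega$ be a Liouville domain and let $\{k_\lambda\}_{\lambda\in\La}$ be incomplete. Some non-zero function of $X$ vanishes on $\La$, so $\La$ has no limit points in $\Omega$. Take an analytic function $W$ whose zeros are simple and form the set $\La$. Put
$$
Y:=\{g \mbox{ analytic on }\Omega: Wg\in X\},\qquad\|g\|_Y:=\|Wg\|_X.
$$
This is a non-zero Hilbert space of analytic functions. It inherits the division property from $X$, so its functions have no common zero.

Apply Theorem 5 to $Y$ with $f_0=0$. Since $\La$ is at most countable, a generic $g\in Y$ also has no zeros on $\La$. For such $g$, the function $f=Wg\in X$ has only simple zeros. Its zero set $Z$ contains $\La$, and every $h\in X$ vanishing on $Z$ is a multiple of $f$.

Pick $w\in\Omega\setminus Z$ and set $\Gamma=Z\cup\{w\}$. The system $\{k_\lambda\}_{\lambda\in\Gamma}$ is complete. It is also minimal. Indeed, $f$ vanishes at all points of $\Gamma$ except $w$, and for $\lambda\in Z$ the function
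$$
\frac{z-w}{z-\lambda}f(z)=f(z)+(\lambda-w)\frac{f(z)}{z-\lambda}
$$
belongs to $X$ and vanishes at all points of $\Gamma$ except $\lambda$.

(ii) Let $\theta$ be a bounded non-constant analytic function on $\Omega$. The space of analytic functions that are square integrable over $\Omega$ with the weight $e^{-\pi|z|^2}$ has the division property. Let $\{k_\lambda\}_{\lambda\in\Gamma}$ be a minimal system in it, and let $\lambda\in\Gamma$. There is $f\ne0$ in the space which vanishes on $\Gamma\setminus\{\lambda\}$. Then $(\theta-\theta(\lambda))f$ is a non-zero element vanishing on $\Gamma$, so the system is incomplete.

\subsection{Proof of Theorem 6}
For $y\in H$ put
$$
h_y(z):=\langle(z-T)^{-1}b,y\rangle,\qquad z\in\Omega:=\C\setminus K.
$$
The Laurent coefficients of $h_y$ at infinity are $\langle T^nb,y\rangle$. Since $b$ is cyclic, the conjugate linear map $y\mapsto h_y$ is injective. So the functions $h_y$, with the norm $\|h_y\|=\|y\|$, form a Hilbert space $X$ of analytic functions on the Liouville domain $\Omega$. By Theorem 5 with $f_0=-1$, for generic $a$ the function $f=h_a-1$ has simple zeros, and only its multiples in $X$ vanish at all of them.

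Let $f(\lambda)=0$ and $v=(\lambda-T)^{-1}b$. Then
$$
Tv+\langle v,a\rangle b=(\lambda v-b)+b=\lambda v.
$$
If $y$ is orthogonal to all these eigenvectors, then $h_y=cf$. At infinity $h_y$ tends to $0$ and $f$ tends to $-1$. Hence $c=0$ and $y=0$.

\section{Proof of Theorem 2}

The implication (ii)$\Rightarrow$(i) is clear.

\subsection{(iii) implies (ii)}
By the spectral theorem, $N$ is an orthogonal sum of at most countably many operators of multiplication by the independent variable on spaces $L^2(\mu_j)$, and all $\mu_j$ are $\gamma$-singular. If the multiplicity is at most $m$, then $m$ summands suffice. We perturb each summand separately, with summable trace norms. So it is enough to consider multiplication $N$ by $\zeta$ on $H=L^2(\mu)$, with $\mu$ $\gamma$-singular. Given $0<\eps<1$, we will find $a,b\in H$ of norm less than $\eps$ such that $N+\langle\cdot,a\rangle b$ has a complete system of eigenvectors.

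Choose removable compact sets $\emptyset=K_0\subset K_1\subset\dots$ whose union carries $\mu$. Let $H_n\subset H$ consist of the functions vanishing off $K_n$. By Lavrentiev's theorem, the polynomials are dense in $C(K_n)$. Hence every $b\in H_n$ which is non-zero a.e.\ on $K_n$ is cyclic for $N|_{H_n}$.

For $a,b\in H_n$ put
$$
\psi_{a,b}(z):=\int_{K_n}\frac{b(\zeta)\overline{a(\zeta)}}{z-\zeta}\,d\mu(\zeta),\qquad z\notin K_n.
$$
Call $\lambda$ an $n$-root of the pair $(a,b)$ if $\lambda\notin K_n$, $\psi_{a,b}(\lambda)=1$ and $\psi_{a,b}'(\lambda)\neq0$. Then $b/(\lambda-\zeta)$ is an eigenvector of $N+\langle\cdot,a\rangle b$ with eigenvalue $\lambda$. We need two observations.

(A) By Hurwitz's theorem, an $n$-root persists under small changes of $a$ and $b$ within $H_n$. The root and its eigenvector depend continuously on $(a,b)$.

(B) Given finitely many $n$-roots of $(a,b)$, there are $t\in\C$ arbitrarily close to $1$ such that the corresponding $n$-roots of $(a,tb)$ are $(n+1)$-roots. Indeed, each root $\lambda(t)$ solves $\psi_{a,b}(\lambda(t))=1/t$, so $t\mapsto\lambda(t)$ is a local homeomorphism near $t=1$. Since $K_{n+1}$ is closed and nowhere dense, the values of $t$ with $\lambda(t)\in K_{n+1}$ form a nowhere dense set.

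Fix vectors $x_n\in H_n$ such that every tail of the sequence $(x_n)$ is dense in $H$. We construct by induction the following objects:
\begin{itemize}
\item vectors $a_n,b_n\in H_n$, with $b_n\ne0$ a.e.\ on $K_n$;
\item increasing finite index sets $I_n$ and constants $c_i$, $i\in I_n$;
\item $n$-roots $\lambda_{i,n}$, $i\in I_n$, of $(a_n,b_n)$, not necessarily distinct.
\end{itemize}
We start with $a_0=b_0=0$ and $I_0=\emptyset$. Writing $v_{i,n}:=c_ib_n/(\lambda_{i,n}-\zeta)$, we require that
\begin{multline}\label{step}
\|a_n-a_{n-1}\|+\|b_n-b_{n-1}\|\\
+\sum_{i\in I_{n-1}}\big(|\lambda_{i,n}-\lambda_{i,n-1}|+\|v_{i,n}-v_{i,n-1}\|\big)<\eps2^{-n},
\end{multline}
\begin{equation}\label{appr}
\Big\|x_n-\sum_{i\in I_n\setminus I_{n-1}}v_{i,n}\Big\|<2^{-n}.
\end{equation}

To pass from $n-1$ to $n$, we make three changes. First, by (B), we replace $b_{n-1}$ with $tb_{n-1}$ so that the roots indexed by $I_{n-1}$ become $n$-roots. Second, we add a small non-zero constant on $K_n\setminus K_{n-1}$. This gives $b_n$, which is cyclic for $N|_{H_n}$. Third, we move $a_{n-1}$ to a nearby vector $a_n\in H_n$ for which the conclusion of Theorem 6 holds with $T=N|_{H_n}$, $K=K_n$ and $b=b_n$.

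By (A), these changes can be made so small, one after another, that the old roots persist and (\ref{step}) holds. The eigenvectors attached to the $n$-roots of $(a_n,b_n)$ are now complete in $H_n$. A finite linear combination of them approximates $x_n$. We give its terms new indices, and obtain (\ref{appr}).

By (\ref{step}), the limits $a=\lim a_n$, $b=\lim b_n$, $\lambda_i=\lim\lambda_{i,n}$ and $v_i=\lim v_{i,n}$ exist, and $\|a\|,\|b\|<\eps$. Passing to the limit in the eigenvalue equations gives
$$
Nv_i+\langle v_i,a\rangle b=\lambda_iv_i.
$$
By (\ref{step}) and (\ref{appr}), the distance from $x_n$ to the span of the vectors $v_i$ is less than $2^{1-n}$. Hence this span is dense in $H$.

\subsection{(i) implies (iii)}
Assume that the spectral measure $\mu$ is not $\gamma$-singular, and take $\mu_0$ from Lemma 1. Let $L^0$ be the space of $\mu_0$-measurable functions with the topology of convergence in measure. Let $T=N+F$, where $F$ is of trace class. We will construct a non-zero continuous linear map $\Psi:H\to L^0$ such that
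\begin{equation}\label{int}
(\Psi Tx)(z)=z\,(\Psi x)(z),\qquad x\in H.
\end{equation}
This suffices. If $(T-\lambda)^nx=0$, then $(z-\lambda)^n\Psi x=0$, and so $\Psi x=0$, because $\mu_0$ has no atoms. Thus all root vectors lie in the proper closed subspace $\ker\Psi$, and $T$ is not triangular.

\medskip\noindent{\bf 1}. We may assume that $H=\bigoplus_{j\geq1}L^2(\mu|_{\Delta_j})$, where $\Delta_j$ are Borel sets with $\Delta_1=\C$, and that $N$ is multiplication by $\zeta$. Denote the components of $x\in H$ by $x^j$, and put $[x,y]:=\sum_jx^j\overline{y^j}\in L^1(\mu)$. Write
$$
F=\sum_{k\geq1}\langle\cdot,a_k\rangle b_k,\qquad A^2:=\sum_k\|a_k\|^2<\infty,\quad B^2:=\sum_k\|b_k\|^2<\infty.
$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\int\Big(\sum_k|[x,a_k]|^2\Big)^{1/2}d\mu\leq A\|x\|,\qquad
\int\Big(\sum_{k,l}|[b_l,a_k]|^2\Big)^{1/2}d\mu\leq AB.
\end{equation}
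By Lemma 1, for $\mu_0$-almost every $z$ the matrix
$$
G_{lk}(z):=\Ca[b_l,a_k](z)
$$
defines a Hilbert--Schmidt operator $G(z)$ on $\ell^2$. Also, the sequence $\beta(z):=(b_l^1(z))_{l\geq1}$ belongs to $\ell^2$ almost everywhere.

Fix $x\in H$ and put $\alpha_l=\langle x,a_l\rangle$, so that $(\alpha_l)\in\ell^2$. We have $Tx=\zeta x+\sum\alpha_lb_l$. Since $\Ca:L^1(\mu)\to L^0$ is continuous, (\ref{comm}) shows that $\mu_0$-a.e.
\begin{equation}\label{two}
\begin{split}
\Ca[Tx,a_k]&=z\,\Ca[x,a_k]+\alpha_k+\sum_l\alpha_lG_{lk},\\
(Tx)^1&=zx^1+\sum_l\alpha_l\beta_l.
\end{split}
\end{equation}

\medskip\noindent{\bf 2}. Consider the operator
$$
M(z):\ell^2\oplus\C\to\ell^2,\qquad M(z)(w,c):=w+G(z)w+c\beta(z).
$$
It is a compact perturbation of the map $(w,c)\mapsto w$. Hence it is a Fredholm operator of index one, and its kernel is non-trivial. The orthogonal projection $P(z)$ onto the kernel is the strong limit of $\exp(-nM(z)^*M(z))$, so it depends measurably on $z$. In a fixed orthonormal basis of $\ell^2\oplus\C$ there is a vector $q$ such that $P(z)q\neq0$ on a set of positive $\mu_0$-measure. Put $(w(z),c(z)):=P(z)q$. This vector has norm at most one, and
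\begin{equation}\label{ker}
w_l+\sum_kG_{lk}w_k+c\beta_l=0\qquad\mu_0\mbox{-a.e.},\quad l\geq1.
\end{equation}

\medskip\noindent{\bf 3}. Define
$$
\Psi x:=\sum_kw_k\,\Ca[x,a_k]+c\,x^1.
$$
By (\ref{cs}) and Lemma 1 (ii), the series converges $\mu_0$-a.e.\ and $\Psi:H\to L^0$ is continuous. From (\ref{two}) and (\ref{ker}) we get
$$
\Psi Tx-z\Psi x=\sum_l\alpha_l\Big(w_l+\sum_kG_{lk}w_k+c\beta_l\Big)=0.
$$
Here the double series converges absolutely, since $G(z)$ is Hilbert--Schmidt. This proves (\ref{int}).

Finally, suppose that $\Psi=0$. By (\ref{ker}) we have $\Psi b_l=-w_l$, so $w=0$ a.e. Taking $x=(1,0,0,\dots)$, we then get $c=0$ a.e. This contradicts the choice of $q$. Theorem 2 is proved.

\medskip\noindent{\bf Proof of Corollary 2}. If $K$ is removable, apply Theorem 6. Otherwise, take a measure $\nu$ on $K$ as in Proposition 1 (i). Its restriction to any compact set of positive measure has the same properties, so $\nu$ vanishes on all removable compact sets. Multiplication by $z$ on $L^2(\nu)$ is cyclic by Bram's theorem \cite{br}. By Theorem 2, none of its rank one perturbations has a complete system of eigenvectors.

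\section{Proof of Lemma 1}

Among the countable unions of removable compact sets there is one, say $E$, of the largest $\mu$-measure. Let $\mu_0$ be the restriction of $\mu$ to $\C\setminus E$. Then $\mu_0\ne0$, and $\mu_0$ vanishes on every removable compact set. In particular, it has no atoms.

\medskip\noindent{\bf 1}. Let $u\in L^1(\mu)$. The points at which a finite value $\Ca u(z)$ does not exist form a Borel set. By Proposition 1, all compact subsets of this set are removable. By inner regularity, it has $\mu_0$-measure zero.

The identity $\zeta/(\zeta-z)=z/(\zeta-z)+1$ gives (\ref{comm}) at every point where $\Ca u(z)$ exists and $\mu(\{z\})=0$. The atoms of $\mu$ form an at most countable set, which is $\mu_0$-null. This proves (i).

\medskip\noindent{\bf 2}. The truncated Cauchy integrals are continuous linear maps from $L^1(\mu)$ to $L^0$, and they converge to $\Ca$ on every function. By the Banach--Steinhaus theorem (\cite{ru}, Theorem 2.8), $\Ca$ is continuous. So, for fixed $\eps>0$,
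$$
\omega(t):=\sup_{\|u\|_1\leq t}\mu_0\{|\Ca u|>\eps\}\to0\quad\mbox{as } t\to0.
$$

We pass to sequences by the Gaussian averaging of Marcinkiewicz and Zygmund. Assume that $\int(\sum|u_k|^2)^{1/2}d\mu\leq\delta$. Let $\xi_k$ be independent standard complex Gaussian variables, so that ${\mathbb E}|\xi_k|^2=1$ and ${\mathbb P}(|\xi_k|>1)=1/e$. Put
$$
u:=\sum_{k\leq n}\xi_ku_k,\qquad S_n:=\Big(\sum_{k\leq n}|\Ca u_k|^2\Big)^{1/2}.
$$
Then ${\mathbb E}\|u\|_1\leq\delta$, and so ${\mathbb P}(\|u\|_1>\sqrt\delta)\leq\sqrt\delta$. For $\mu_0$-almost every $z$, the variable $\Ca u(z)$ has the same distribution as $S_n(z)\xi_1$. By Fubini's theorem,
$$
e^{-1}\mu_0\{S_n>\eps\}\leq{\mathbb E}\,\mu_0\{|\Ca u|>\eps\}\leq\omega(\sqrt\delta)+\sqrt\delta\,\mu_0(\C).
$$
The right-hand side does not depend on $n$, and it is less than $\eps/e$ for small $\delta$. Letting $n\to\infty$, we obtain (ii).

\end{document}
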